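\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Null-Homotopic Cores and Dehn Filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\bdry{\partial}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\maketitle

\begin{abstract}
We prove that a non-trivial Dehn surgery on a non-trivial null-homotopic knot in a closed oriented 3-manifold $Y$ never gives back the oriented manifold $Y$. Thus null-homotopic knots are determined by their complements, which answers a question of Boileau. If $Y$ has no lens space summand, every such surgery changes the fundamental group.

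\medskip
\noindent{\it Key Words and Phrases:} Dehn filling, singular disc, null-homotopic knot, knot complement problem, Property P.

\medskip
\noindent{\it Mathematics Subject Classification:} 57K30, 57K31, 57R58.
\end{abstract}

\section{Introduction and Statements}

Dehn surgery is understood far better in the 3-sphere than anywhere else. If $K$ is a non-trivial knot in $S^3$, then no non-trivial surgery on $K$ yields $S^3$, by a theorem of Gordon and Luecke \cite{GL}. Indeed none yields a simply connected manifold; this is Property P, proved by Kronheimer and Mrowka \cite{KMP}. One way to seek versions of these theorems in an arbitrary 3-manifold is to retain a single feature of knots in $S^3$, namely that they bound singular discs.

We first fix our terminology. All 3-manifolds are compact, connected and oriented, and $Y\cong Y'$ means that there is an orientation-preserving homeomorphism. A {\it lens space} has non-trivial finite cyclic fundamental group. Let $K$ be a knot in a closed 3-manifold $Y$, with exterior $E$ and meridian $\mu$. We write $Y_r(K)$ or $E(r)$ for the Dehn filling of $E$ along a slope $r$. The knot is {\it trivial} if it bounds an embedded disc, and {\it null-homotopic} if it bounds a singular one. A null-homotopic knot has a Seifert surface, whose boundary is the preferred longitude $\lambda\subset \bdry E$.

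Oertel showed that a singular disc bounded by the core of a filling leaves an essential surface in the unfilled manifold. The statement was formulated by Agol, who used a weaker form of it to bound the lengths of exceptional slopes \cite{Agol}.

\begin{proposition}\label{OertelProp} {\rm (See \cite{Oertel}.)} Suppose a non-zero multiple of the core of $E(r)$ bounds a singular disc. Then there is an incompressible, $\bdry$-incompressible map of a planar surface to $E$ such that one boundary curve is homotopic in the filling torus to that multiple of the core, and all the others are embedded with slope $r$.
\end{proposition}

It is natural to ask whether such a disc can exist for two different fillings of $E$. As we shall see, this is what happens if surgery on a null-homotopic knot in $Y$ gives back $Y$. Boileau asked whether this can occur for a non-trivial knot \cite[Problem 1.80]{Kirby}. His question is the null-homotopic case of the Oriented Knot Complement Conjecture \cite[Problem 1.81]{Kirby}. Gordon and Luecke argue by intersecting two embedded planar surfaces, and their method is not available for singular ones.

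Several cases have been settled. When $b_1(Y)>0$, sutured manifold theory applies; see Gabai \cite{Gabai} and Lackenby \cite{Lackenby}. Gainullin \cite{Gainullin} treated the case in which $Y$ is an L-space. The closest earlier result we know is that of Daemi and Lidman \cite{DL}. Using instanton homology and $SU(2)$ representation varieties, they answer the question for manifolds whose fundamental group satisfies an additional algebraic condition. We answer it for all $Y$.

\begin{thm}\label{MainThm} Suppose $K$ is a non-trivial null-homotopic knot in a closed oriented 3-manifold $Y$, and $r$ is a slope other than the meridian. Then there is no orientation-preserving homeomorphism from $Y_r(K)$ to $Y$.
\end{thm}

The theorem yields Property P for null-homotopic knots.

\begin{corollary}\label{PCor} Suppose, in addition, that $Y$ has no lens space summand. Then $\pi_1(Y_r(K))$ is not isomorphic to $\pi_1(Y)$.
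\end{corollary}

Neither the orientation in the theorem nor the hypothesis of the corollary can be dropped. The sister of the figure eight knot exterior has fillings $L(5,1)$ and $-L(5,1)$ whose cores are null-homologous, hence null-homotopic; see \cite{MV}.

\begin{corollary}\label{ComplementCor} Let $K_1$ and $K_2$ be knots in a closed oriented 3-manifold $Y$, with $K_1$ null-homotopic. If there is an orientation-preserving homeomorphism between their exteriors, then there is an orientation-preserving homeomorphism of $Y$ taking $K_1$ to $K_2$. If $Y$ has no lens space summand, the same holds with ``orientation-preserving'' deleted in both places.
\end{corollary}

The next corollary says that, lens space summands apart, a degree one disc as in Proposition \ref{OertelProp} exists for at most one slope.

\begin{corollary}\label{SlopeCor} Suppose $\bdry E$ is an incompressible torus, $r\ne s$, and the cores of $E(r)$ and $E(s)$ are both null-homotopic. Then both fillings have lens space summands, and $E(r)\not\cong E(s)$.
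\end{corollary}

\begin{corollary}\label{VolumeCor} In the situation of Theorem \ref{MainThm}, if $Y$ and $Y_r(K)$ are both hyperbolic, then $Y_r(K)$ has strictly larger volume than $Y$.
\end{corollary}

Our proof has two inputs from the literature. We state them here in the form we need, and deduce them from published theorems in Section \ref{Other}. The first is due in substance to Gabai.

\begin{proposition}\label{GabaiProp} Suppose $E$ is irreducible, $\bdry E$ is a torus, and $b_1(E)\ge 2$. Then for all but at most one slope $r$, the core of the filling has infinite order in $\pi_1(E(r))$.
\end{proposition}

To state the second we need a definition. Let $e=\mathrm{diag}(i,-i)\in\mathfrak{su}(2)$.

\begin{defn} For a null-homotopic knot $K$, let $\Pi(K)\subset\R^2$ be the set of pairs $(\alpha,\beta)$ for which there is a representation $\rho\colon\pi_1(E)\to SU(2)$ with
$$\rho(\mu)=\exp(\alpha e),\qquad \rho(\lambda)=\exp(\beta e).$$
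This set is closed, since the space of representations is compact. It is invariant under $(\alpha,\beta)\mapsto(-\alpha,-\beta)$ and under translation by $(2\pi\Z)^2$.
\end{defn}

\begin{proposition}\label{FloerProp} Suppose $K$ is a non-trivial null-homotopic knot in a rational homology sphere. Then for every smooth, odd, $2\pi$-periodic function $\varphi\colon\R\to\R$, the set $\Pi(K)$ contains a point of the form $(\alpha,\pi+\varphi(\alpha))$.
\end{proposition}

For knots in $S^3$ this is the method of Kronheimer and Mrowka \cite{KMD}. If a surgery is simply connected, they find a curve of the given form that misses $\Pi(K)$. The curve runs close to the lines on which $\mu$ or the surgery slope has central holonomy. We use a curve of the same kind. The difficulty in a general manifold is at the origin, where these lines meet. Every representation of $\pi_1(Y)$ lies over that point. Such representations may be degenerate, and branches of $\Pi(K)$ may issue from them and block the way.

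The new part of the argument controls these branches. Counting the punctures of a singular disc in the group ring $\Z[\pi_1(Y)]$ gives an element $L$, and we show that the slope of any branch is an eigenvalue of $L$ in some orthogonal representation. The same element determines the twisted intersection form of the trace of the surgery. A branch in the wrong direction would make this form indefinite, and so would change a $\rho$-invariant of $Y$. The change always has the same sign. If the surgery returns $Y$, it can be repeated, and the $\rho$-invariants of $Y$ would then be unbounded, which is impossible.

\section{Proof of Main Theorem}\label{MainProof}

\begin{proof}{\it (Theorem \ref{MainThm}.)} Let $Y'=Y_r(K)$, and suppose that $Y'\cong Y$.

We may assume that $E$ is irreducible. Indeed, write $E=E_1\# Z$ with $E_1$ irreducible and $Z$ closed. Then $Y=Y_1\# Z$ and $Y'=Y_1'\# Z$, where $Y_1$ and $Y_1'$ are the corresponding fillings of $E_1$. The knot $K$ is non-trivial in $Y_1$. It is null-homotopic there, because $\pi_1(Y_1)$ is a free factor of $\pi_1(Y)$. Uniqueness of the oriented prime decomposition gives $Y_1'\cong Y_1$.

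If $r=a\mu+b\lambda$, then $H_1(Y')=H_1(Y)\oplus\Z/a\Z$. So we can write $r=\mu+n\lambda$ with $n\ne0$. We orient $\lambda$ parallel to $K$, and $\mu$ so that it links $K$ positively. Reversing the orientation of $Y$ then changes the sign of $n$, so we may assume $n>0$.

Let $\Gamma=\pi_1(E)$, let $N$ be the normal closure of $\mu$ in $\Gamma$, and let $G=\Gamma/N=\pi_1(Y)$. Since $K$ is null-homotopic, $\lambda\in N$. Therefore the quotient map $\Gamma\to G$ factors through an epimorphism
$$q\colon\pi_1(Y')\to G.$$
The group $G$ is finitely generated and residually finite, by geometrization and \cite{Hempel}, so it is Hopfian. As $\pi_1(Y')$ is isomorphic to $G$, the map $q$ is an isomorphism. In other words,
\begin{equation}\label{Normal}
\text{$N$ is also the normal closure of $\mu\lambda^n$.}
\end{equation}
There are two cases, and each leads to a contradiction.

\bigskip
\noindent{\it Case 1.} $b_1(Y)>0$. Then $b_1(E)\ge2$. The core of $Y'$ is homotopic to $\lambda$, so it is null-homotopic by (\ref{Normal}). Thus two different fillings of $E$ have null-homotopic cores, contrary to Proposition \ref{GabaiProp}.

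\bigskip
\noindent{\it Case 2.} $b_1(Y)=0$. We proceed in four steps.

\bigskip
\noindent{\it Step 1. The element of the group ring.} Make a singular disc bounded by $\lambda$ transverse to $K$. Its punctures give an expression
\begin{equation}\label{Word}
\lambda=\prod_{j=1}^m g_j\,\mu^{\epsilon_j}g_j^{-1},\qquad g_j\in\Gamma,\quad \epsilon_j=\pm1 .
\end{equation}
Using the same letters for the images of the $g_j$ in $G$, define elements of $\Z[G]$ by
$$L=\sum_{j=1}^m\epsilon_jg_j,\qquad u=1+nL .$$
The coefficients of $L$ add up to zero, because in $H_1(E)$ the class of $\lambda$ vanishes and that of $\mu$ has infinite order.

We interpret $L$ in the universal cover $\tilde Y$. The preimage of $K$ is a union of disjoint circles $g\tilde K$, one for each $g\in G$. The preimage $\tilde E$ of $E$ has fundamental group $N$. Thus $H_1(\tilde E)=N/[N,N]$, and the action of $G$ by deck transformations is the action by conjugation. Let $\tilde\mu$ and $\tilde\lambda$ be the lifts of $\mu$ and $\lambda$ next to $\tilde K$. Then $\tilde\mu$ generates $H_1(\tilde E)$ as a $\Z[G]$-module, and $\tilde\lambda=L\tilde\mu$.

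Every 1-cycle in $\tilde Y$ bounds a finite 2-chain. So disjoint 1-cycles have an integer linking number, which is symmetric and $G$-invariant. The map
$$\Psi\colon H_1(\tilde E)\to\Z[G],\qquad \Psi(z)=\sum_{g\in G}\lk(z,g\tilde K)\,g,$$
is a homomorphism of $\Z[G]$-modules taking the generator $\tilde\mu$ to $1$. Hence it is an isomorphism, and
\begin{equation}\label{Linking}
L=\sum_{g\in G}\lk(\tilde\lambda,g\tilde K)\,g .
\end{equation}
For $g\ne1$ we have $\lk(\tilde\lambda,g\tilde K)=\lk(\tilde K,g\tilde K)=\lk(\tilde K,g^{-1}\tilde K)$. So $g$ and $g^{-1}$ have the same coefficient in $L$. Furthermore, by (\ref{Normal}) the class $\tilde\mu+n\tilde\lambda$ also generates $H_1(\tilde E)$. Applying $\Psi$, we find $v\in\Z[G]$ with $vu=1$.

Now let $\sigma\colon G\to SO(3)$ be a representation, extended linearly to $\Z[G]$. We have shown that {\it $\sigma(u)$ is an invertible symmetric matrix}. Let $\nu(\sigma)$ be the number of its negative eigenvalues. Since no eigenvalue is ever zero, $\nu$ is constant on each connected component of $\mathcal R=\Hom(G,SO(3))$. The space $\mathcal R$ is a compact real algebraic set, so it has finitely many components.

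\bigskip
\noindent{\it Step 2. The matrix $\sigma(u)$ is positive definite for every $\sigma\in\mathcal R$.} Take $n$ parallel copies $K_1,\ldots,K_n$ of $\lambda$ in the neighborhood of $K$. Attach 2-handles to $Y\times[0,1]$ along the curves $K_i\times\{1\}$, each with framing $+1$, and call the result $W$. Each surgery twists the meridian once more along $\lambda$, so $\bdry W=Y'\sqcup -Y$.

The attaching curves are null-homotopic, so $W$ is homotopy equivalent to the wedge of $Y$ and $n$ two-spheres. In particular $\pi_1(W)=G$, and the inclusion of $Y'$ induces $q$. The $i$-th sphere consists of the core of a handle and a singular disc bounded by $K_i$. In the universal cover of $W$, the intersection numbers of the lifted spheres are the linking numbers of the lifted, framed attaching curves. By (\ref{Linking}), the equivariant intersection matrix of the spheres is therefore the $n\times n$ matrix with entries $\delta_{ij}+L$.

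Regard $\sigma$ as a unitary representation on $\C^3$. Then
$$H_2(W;\C^3_\sigma)=H_2(Y;\C^3_\sigma)\oplus(\C^3)^n .$$
The first summand comes from $\bdry W$, so it lies in the radical of the intersection form. On the second summand the form has matrix $I+J\otimes\sigma(L)$, where $J$ is the $n\times n$ matrix of ones. The eigenvalues of $J$ are $n,0,\ldots,0$, so this form is the direct sum of $\sigma(u)$ and an identity matrix of size $3(n-1)$. The twisted signature of $W$ is thus
$$\sign_\sigma(W)=3n-2\nu(\sigma).$$
The same calculation with trivial coefficients gives $\sign(W)=n$, since the coefficients of $L$ add up to zero.

We now use the $\rho$-invariant of Atiyah, Patodi and Singer, which we write as $\varrho$. For a closed oriented 3-manifold $X$ and a representation $\sigma\colon\pi_1(X)\to U(3)$, the number $\varrho(X,\sigma)$ is the difference between the $\eta$-invariant of the signature operator twisted by $\sigma$ and three times the untwisted one. It is invariant under orientation-preserving diffeomorphisms. If $X$ bounds a 4-manifold $W$ over which $\sigma$ extends, it equals $3\sign(W)-\sign_\sigma(W)$ \cite[Theorem 2.4]{APS}; here $X$ may be disconnected. (A different sign convention would not affect the argument.) In our situation this gives
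$$\varrho(Y',\sigma\circ q)-\varrho(Y,\sigma)=2\nu(\sigma).$$
Choose an orientation-preserving diffeomorphism $h\colon Y\to Y'$, and let $\theta$ be the automorphism $q\circ h_*$ of $G$. Then $\varrho(Y,\sigma\circ\theta)-\varrho(Y,\sigma)=2\nu(\sigma)$ for every $\sigma\in\mathcal R$. Summing, we obtain
\begin{equation}\label{Telescope}
\varrho(Y,\sigma\circ\theta^k)-\varrho(Y,\sigma)=2\sum_{j=0}^{k-1}\nu(\sigma\circ\theta^j).
\end{equation}

The left side of (\ref{Telescope}) is bounded independently of $k$. To see this, fix $\sigma_0\in\mathcal R$. For $\sigma$ near $\sigma_0$, the twisted operators form a continuous family on a fixed bundle. Choose $a>0$ such that $\pm a$ are not eigenvalues at $\sigma_0$. The eigenvalues outside $[-a,a]$ make a contribution to $\eta$ that is continuous near $\sigma_0$. The contribution of the others is bounded by their number, which is constant near $\sigma_0$. So $\varrho(Y,\cdot)$ is locally bounded on the compact space $\mathcal R$, and hence bounded.

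On the right side of (\ref{Telescope}) every term is non-negative. Since $\theta$ permutes the finitely many components of $\mathcal R$, infinitely many of the terms are equal to $\nu(\sigma)$. Therefore $\nu(\sigma)=0$.

\bigskip
\noindent{\it Step 3. There is an $\varepsilon\in(0,\pi)$ such that $\Pi(K)$ has no point $(\alpha,\beta)$ with}
\begin{equation}\label{Wedge}
0<\alpha\le\varepsilon,\qquad |\beta|\le\varepsilon,\qquad \alpha+n\beta\le0 .
\end{equation}
If not, there are points $(\alpha_k,\beta_k)\in\Pi(K)$ tending to the origin, with $\alpha_k>0$ and $\alpha_k+n\beta_k\le0$. Let $\rho_k\colon\Gamma\to SU(2)$ be corresponding representations. After passing to a subsequence they converge to a representation $\rho$. Since $\rho(\mu)=1$, we may regard $\sigma=\Ad\circ\rho$ as a point of $\mathcal R$, acting on $\mathfrak{su}(2)=\R^3$. Applying $\rho_k$ to (\ref{Word}) gives
$$\exp(\beta_ke)=\prod_{j=1}^m\exp\bigl(\epsilon_j\alpha_k\Ad_{\rho_k(g_j)}e\bigr).$$
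All the factors are near the identity, so we may take logarithms:
$$\beta_ke=\alpha_k\sum_{j=1}^m\epsilon_j\Ad_{\rho_k(g_j)}e+O(\alpha_k^2).$$
Divide by $\alpha_k$ and pass to the limit. We find that $\beta_k/\alpha_k$ converges to a number $t$ with $\sigma(L)e=te$. Then $1+nt$ is an eigenvalue of $\sigma(u)$, so it is positive by Step 2. But it is the limit of the non-positive numbers $(\alpha_k+n\beta_k)/\alpha_k$, a contradiction.

\bigskip
\noindent{\it Step 4. A curve missing $\Pi(K)$.} Counting intersections with a Seifert surface modulo 2 gives a character $\Gamma\to\{\pm1\}$ which is $-1$ on $\mu$ and $1$ on $\lambda$. Multiplying representations by this character shows that $\Pi(K)$ is invariant under $(\alpha,\beta)\mapsto(\alpha+\pi,\beta)$. By (\ref{Normal}), a representation which kills either $\mu$ or $\mu\lambda^n$ kills $N$, and so kills $\lambda$. It follows that
\begin{equation}\label{Lines}
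\text{if $(\alpha,\beta)\in\Pi(K)$ and either $\alpha\in\pi\Z$ or $\alpha+n\beta\in\pi\Z$, then $\beta\in2\pi\Z$.}
\end{equation}

Consider the polygonal path with successive vertices
$$(0,-\pi),\quad(0,-\varepsilon/n),\quad(\varepsilon,-\varepsilon/n),\quad(\pi,-\pi/n),\quad(\pi,-\pi).$$
Its last edge is a single point if $n=1$. Along the whole path $-\pi\le\beta<0$. The first, third and fourth edges lie on the lines $\alpha=0$, $\alpha+n\beta=0$ and $\alpha=\pi$, respectively. So they miss $\Pi(K)$ by (\ref{Lines}). The second edge, apart from its initial point, lies in the region (\ref{Wedge}). Thus the path is disjoint from $\Pi(K)$.

Since $\Pi(K)$ is closed, we can approximate the path by the graph of a smooth function $b\colon[0,\pi]\to\R$ which equals $-\pi$ near both ends and whose graph misses $\Pi(K)$. Extend $b+\pi$ to a smooth, odd, $2\pi$-periodic function $\varphi$. Proposition \ref{FloerProp} provides a point $(\alpha,\pi+\varphi(\alpha))$ of $\Pi(K)$. By the symmetries of $\Pi(K)$ we may take $\alpha\in[0,\pi]$, and we may subtract $2\pi$ from the second coordinate. Then $(\alpha,b(\alpha))\in\Pi(K)$. This contradiction completes the proof.
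\end{proof}

\section{Proofs of Other Results}\label{Other}

\begin{proof}{\it (Proposition \ref{GabaiProp}.)} Following Gabai, call a 3-manifold $V$ with two boundary tori an {\it $I$-cobordism} if the first homology of each torus injects into $H_1(V)$. We use the following case of \cite[Theorem 1.8]{Gabai}. Let $M$ be irreducible with torus boundary, and let $S\subset M$ be a closed, Thurston norm minimizing surface representing a non-zero class. Suppose every $I$-cobordism in $M-S$ from $\bdry M$ to another torus is a collar. Then, with at most one exception, each filling of $M$ has a taut foliation transverse to the core, and the core has infinite order in the fundamental group.

Since $b_1(E)\ge2$, we have $H_2(E)\ne0$, so there is such a surface $S$ in $E$. Let $V\subset E-S$ be an $I$-cobordism from $\bdry E$ to a torus $T$, and let $M$ be the closure of $E-V$. The torus $T$ is incompressible in $V$ for homological reasons. It is incompressible in $M$, since otherwise the irreducibility of $E$ would make $M$ a solid torus, which cannot contain $S$. By Haken finiteness we can choose $V$ maximal. The union of two $I$-cobordisms along a common torus is again an $I$-cobordism, and $S$ is still norm minimizing in $M$. So Gabai's theorem applies to $M$.

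The kernel of $H_1(\bdry V;\Q)\to H_1(V;\Q)$ has dimension two, so the two tori have the same image in $H_1(V;\Q)$. This gives a bijection $r\mapsto r^*$ from slopes on $\bdry E$ to slopes on $T$. Suppose the core $c$ of $M(r^*)$ has infinite order; this holds for all but at most one $r$. Choose a homomorphism $\psi\colon\pi_1(V)\to\Z$ which vanishes on $r$ but not on all of $\pi_1(\bdry E)$. It extends over the filling torus, and is non-zero on the core of that torus. On $\pi_1(T)$ it vanishes on $r^*$, and takes a value $d\ne0$ on a curve representing $c$. By van Kampen's theorem we obtain a homomorphism
$$\pi_1(E(r))\to\pi_1(M(r^*))*_{c=t^d}\langle t\rangle$$
which sends the core of $E(r)$ to a non-zero power of $t$. The infinite cyclic group $\langle t\rangle$ injects into the amalgam, so this core has infinite order.
\end{proof}

\begin{proof}{\it (Proposition \ref{FloerProp}.)} Let $Y_0=E(\lambda)$, and let $w$ be the core of this filling. For a closed 3-manifold $X$ and a 1-cycle $w$, we write $I^\#(X;w)$ for framed instanton homology with complex coefficients. It is defined using the Chern--Simons functional on $X\#T^3$, for the $SO(3)$ bundle whose class $w_2$ is dual to the sum of $w$ and a circle factor of $T^3$. The pair $(X,w)$ is {\it admissible} if $w$ has odd intersection number with some closed oriented surface. In that case Floer's group $I(X;w)$ is also defined. We use the following results.

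\begin{enumerate}
\item[(a)] (Ni \cite{Ni}, extending Hom and Lidman \cite{HL}.) If $K$ is a non-trivial null-homotopic knot whose exterior has no $S^1\times S^2$ summand, then $Y_0$ has no $S^1\times S^2$ summand.
\item[(b)] (Kronheimer and Mrowka \cite[Theorem 7.21]{KMS}.) If $X$ is irreducible and $(X,w)$ is admissible, then $I(X;w)\ne0$.
\item[(c)] (Scaduto \cite[Theorem 1.3 and Section 9]{Scaduto}.) If $(X,w)$ is admissible and $I(X;w)\ne0$, then $I^\#(X;w)\ne0$. Indeed $I^\#(X;w)$ is computed from the kernel of the nilpotent operator $U^2-64$ on $I(X;w)$, where $U$ is Floer's degree four operator.
\item[(d)] (Scaduto \cite[Corollary 1.4 and Section 7]{Scaduto}.) If $X$ is a rational homology sphere, then $I^\#(X;w)$ has Euler characteristic $\pm|H_1(X)|$ for every $w$. The group $I^\#$ of a connected sum is the tensor product of the groups of the summands.
\end{enumerate}

Since $b_1(Y)=0$, the exterior $E$ contains no non-separating sphere, and $b_1(Y_0)=1$. By (a), $Y_0=X_1\#X_2$, where $X_1$ is irreducible with $b_1=1$ and $X_2$ is a rational homology sphere. Write $w=w_1+w_2$ accordingly in homology. A capped-off Seifert surface meets $w$ once, and $H_2(Y_0)=H_2(X_1)$. So $(X_1,w_1)$ is admissible. Now (b), (c) and (d) give
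$$I^\#(Y_0;w)=I^\#(X_1;w_1)\otimes I^\#(X_2;w_2)\ne0 .$$
A similar use of Scaduto's results appears in \cite{GSZ}.

The rest is the holonomy perturbation argument of \cite{BD} and \cite{KMD}. Since $\varphi$ is odd and periodic, it is the derivative of an even periodic function, which defines a smooth class function on $SU(2)$. Perturb the Chern--Simons functional by applying this class function to the holonomy around circles parallel to $w$ in the filling torus. A critical point of the perturbed functional is flat outside the filling torus, so it gives a representation $\rho\colon\pi_1(E)\to SU(2)$. The calculation in \cite{BD} and \cite{KMD} shows that, with the appropriate sign for the perturbation and after conjugation,
$$\rho(\mu)=\exp(\alpha e),\qquad\rho(\lambda)=-\exp(\varphi(\alpha)e)$$
for some $\alpha$. The minus sign comes from $w$.

The perturbation is supported away from the $T^3$ summand, on which every flat connection is irreducible. So no reducible critical points appear as the perturbation is turned on, and the perturbed functional also computes $I^\#(Y_0;w)$. This group is non-zero, so there is a critical point. It gives the required point of $\Pi(K)$.
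\end{proof}

For the corollaries we use an observation of Boileau and Wang \cite{BW}.

\begin{lemma}\label{DegreeLemma} If $K\subset Y$ is null-homotopic, then for every slope $r$ the natural epimorphism $q\colon\pi_1(Y_r(K))\to\pi_1(Y)$ is induced by a map of degree one.
\end{lemma}

\begin{proof} The inclusion of a regular neighborhood of $K$ is null-homotopic. So the identity of $Y$ is homotopic to a map $f$ which is constant on that neighborhood. Extend $f|_E$ over the new solid torus by the same constant. Counting preimages of a regular value other than the constant shows that the new map has the same degree as $f$.
\end{proof}

\begin{proof}{\it (Corollary \ref{PCor}.)} Let $Y'=Y_r(K)$, and suppose $\pi_1(Y')$ is isomorphic to $\pi_1(Y)$. We show that $Y'\cong Y$, contradicting Theorem \ref{MainThm}. By the Hopf property, $q$ is an isomorphism. By Lemma \ref{DegreeLemma}, it carries the fundamental class of $Y'$ in $H_3(\pi_1(Y'))$ to that of $Y$.

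By the Kurosh subgroup theorem and geometrization, $Y'$ and $Y$ have the same number of $S^1\times S^2$ summands, and their remaining prime summands $Y_i'$, $Y_i$ can be paired so that $q$ maps $\pi_1(Y_i')$ onto a conjugate of $\pi_1(Y_i)$. The group $H_3$ of a free product is the direct sum of those of the factors, and conjugation acts trivially on homology. So we obtain isomorphisms $q_i\colon\pi_1(Y_i')\to\pi_1(Y_i)$ which respect fundamental classes.

If $Y_i$ is aspherical, $q_i$ is induced by a homeomorphism \cite[Section 2.1]{AFW}, and this homeomorphism preserves orientation. Otherwise $Y_i$ is spherical with non-cyclic fundamental group, whose order $m$ is then divisible by 4. In this case too, $Y_i'$ is homeomorphic to $Y_i$ \cite[Section 2.1]{AFW}. If the homeomorphism reversed orientation, some automorphism of $\pi_1(Y_i)$ would act as $-1$ on $H_3(\pi_1(Y_i))=\Z/m\Z$. But automorphisms act on this group as multiplication by squares \cite{HKWZ}, and $-1$ is not a square modulo 4. Thus $Y_i'\cong Y_i$ for every $i$.
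\end{proof}

\begin{proof}{\it (Corollary \ref{ComplementCor}.)} Let $h\colon E_1\to E_2$ be a homeomorphism of the exteriors, and let $r$ be the slope which $h$ takes to the meridian of $K_2$. Then $h$ extends to a homeomorphism $Y_r(K_1)\to Y$ taking the core of the filling to $K_2$. Suppose $K_1$ is non-trivial. If $h$ preserves orientation, then $r$ is the meridian by Theorem \ref{MainThm}. If $Y$ has no lens space summand, then $r$ is the meridian by Corollary \ref{PCor}. In either case the extension is the required homeomorphism.

If $K_1$ is trivial, then $E_2$ is the connected sum of $\pm Y$ and a solid torus. Hence $Y=\pm Y\#\Lambda$, where $K_2$ is a core of a genus one splitting of $\Lambda$. Counting prime summands gives $\Lambda=S^3$. So $K_2$ is trivial, and is isotopic to $K_1$.
\end{proof}

\begin{proof}{\it (Corollary \ref{SlopeCor}.)} The core of a filling is null-homotopic exactly when the filling kills all of $\pi_1(\bdry E)$. So both fillings have fundamental group equal to the quotient of $\pi_1(E)$ by the normal closure of $\pi_1(\bdry E)$. Both cores are non-trivial knots, since $\bdry E$ is incompressible. Now apply Corollary \ref{PCor} and Theorem \ref{MainThm} to each core.
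\end{proof}

\begin{proof}{\it (Corollary \ref{VolumeCor}.)} By Lemma \ref{DegreeLemma} there is a degree one map $Y_r(K)\to Y$. By the theorem of Gromov and Thurston \cite[Chapter 6]{Thurston}, the volume of $Y_r(K)$ is at least that of $Y$, with equality only if the map is homotopic to an isometry. Theorem \ref{MainThm} excludes equality.
\end{proof}

\end{document}
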